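\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\e{\mathrm e}
\newcommand\eps{\varepsilon}
\newcommand\one{\mathbf 1}
\newcommand\sd{\mathsf d}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title[Localization for displaced or interacting impurities]{Localization for Schr\"odinger operators with randomly displaced or interacting impurities}
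\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish Anderson localization and strong dynamical localization at low energies, in every dimension, for repulsive impurities located at the points of a randomly displaced lattice or of a Gibbs point process. The displacements may be Gaussian of any variance, and the single-site potential needs no symmetry. The Gibbs processes include hard spheres at every activity, and no mixing condition is imposed. The same conclusions hold for binary alloys whose occupation variables have finite energy, such as the Ising model at any positive temperature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background and motivation}

An electron in a structurally disordered solid sees identical impurities, frozen at the points of a random set $X\subset\R^d$. Its Hamiltonian is
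\begin{equation}\label{HX}
H_X=-\Delta+\sum_{\zeta\in X}u(\cdot-\zeta)\quad\text{on }L^2(\R^d).
\end{equation}
Only the positions are random, so there is no coupling constant over which to average. There are three classical choices for $X$. A Poisson process describes an ideal gas of impurities. A lattice with independently displaced points describes a snapshot of a vibrating crystal. A Gibbs process describes impurities that interact, as in a quenched liquid.

For the Poisson process, localization at low energies was proved by Germinet, Hislop and Klein \cite{GHK}. They viewed the process as a thinning of a denser one, and so uncovered Bernoulli variables hidden in the configuration. These serve as the free sites in the multiscale analysis of Bourgain and Kenig \cite{BK}, which produces a Wegner estimate inductively. Two properties of the Poisson process are used throughout: a point can be added or removed, and disjoint regions are independent. Each of the other two models lacks one of them.

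In a displaced lattice the points can only be moved, and a move changes the potential by a function of mean zero. For $d\ge2$, localization is known in a semiclassical regime \cite{Klo} and for small displacements in a generic periodic background \cite{GhK}. Klopp, Loss, Nakamura and Stolz \cite{KLNS} proved it for reflection symmetric impurities that stay inside their own cells, under regularity conditions on the law of the displacements. Gaussian displacements, the natural choice for thermal disorder, fall outside all these results. Their Lifshitz tails were determined by Fukushima and by Fukushima and Ueki \cite{F,FU}. In dimensions one and two such a process tolerates neither insertion nor deletion of a point \cite{HS}.

In a Gibbs process points can be added, but correlations may decay slowly or not at all. Lifshitz tails were studied by Nakagawa \cite{N1,N2}. The standard localization theorems for correlated potentials \cite{DK2,AM} require regular conditional distributions for the values of the potential. The multidimensional theory of singular disorder \cite{BK,GK,DS,LZ}, including the recent solution of the lattice Bernoulli problem in all dimensions by Li, Liu and Zhang \cite{LLZ}, concerns independent variables.

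To our knowledge, localization in $d\ge 2$ was open both for Gaussian displacements and for interacting impurities. We prove it for both.

\subsection{Main results}

We write $|x|$ for the supremum norm, $\Lambda_r(x)=\{y\in\Z^d;\ |y-x|\le r\}$, and $\chi_x$ for the indicator of $x+[-\frac12,\frac12)^d$. Balls $B(z,r)$ are Euclidean. The single-site potential is any measurable function with
\begin{equation}\label{u}
u_-\one_{\{|x|\le\delta_-\}}\le u\le u_+\one_{\{|x|\le\delta_+\}},\qquad u_\pm,\delta_\pm\in(0,\infty).
\end{equation}

\begin{definition}\label{defloc}
A random Schr\"odinger operator $H\ge0$ is \emph{localized at low energies} if there are $E_0,m_0,\zeta>0$ and $C<\infty$ such that, with $I=[0,E_0]$:
\begin{enumerate}
\item[(i)] Almost surely the spectrum of $H$ in $I$ is pure point, the eigenvalues in $I$ have finite multiplicity, and their eigenfunctions satisfy $\norm{\chi_y\phi}\le C_\phi\e^{-m_0|y|}$.
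\item[(ii)] For all $x,y\in\Z^d$, with the supremum taken over Borel functions,
\begin{equation}\label{corr}
\E\sup_{|g|\le1}\norm{\chi_y\,g(H)\one_I(H)\chi_x}\le C\e^{-|x-y|^\zeta}.
\end{equation}
\end{enumerate}
\end{definition}

Taking $g(E)=\e^{-itE}$ in \eqref{corr} gives strong dynamical localization.

\begin{theorem}\label{thmdisp}
Let $\{\xi_i\}_{i\in\Z^d}$ be independent, identically distributed vectors whose law has support $\R^d$ and satisfies $\E\,\e^{|\xi_0|^{\alpha}}<\infty$ for some $\alpha>0$. Let $X=\{i+\xi_i\}_{i\in\Z^d}$, counted with multiplicity. Then $H_X$ is localized at low energies.
\end{theorem}

The law of the displacements need not have a density.

A simple point process $X$ is a \emph{Gibbs process} with conditional intensity $\lambda\ge0$ if it satisfies the DLR equations (see \cite{D}). That is, for every cube $Q$, given $X\setminus Q=Y$, the law of $X\cap Q$ on configurations of $n$ points is
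\begin{equation}\label{DLR}
\frac1{Z_Q(Y)\,n!}\prod_{i=1}^n\lambda\bigl(x_i,Y\cup\{x_1,\dots,x_{i-1}\}\bigr)\,dx_1\cdots dx_n ,
\end{equation}
where the product is symmetric in the $x_i$ and $Z_Q(Y)$ is the normalization.

\begin{theorem}\label{thmgibbs}
Let $X$ be a Gibbs process. Suppose that, for some $z_\pm,r_0\in(0,\infty)$,
\[
\lambda(x,Y)\le z_+\ \text{ always},\qquad \lambda(x,Y)\ge z_-\ \text{ if }\dist(x,Y)>r_0 .
\]
Then $H_X$ is localized at low energies.
\end{theorem}

This covers hard spheres, nonnegative pair interactions of finite range, and pair interactions with a hard core and a tail bounded by $C|x|^{-d-\epsilon}$. The temperature and the activity are arbitrary positive numbers, and $X$ may be any solution of the DLR equations. Critical points and phase coexistence are therefore allowed.

\begin{theorem}\label{thmalloy}
Let $X$ be a random subset of $\Z^d$ with finite energy: for some $c>0$ and all $i$,
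\[
c\le\P\bigl\{i\in X\bigm| X\setminus\{i\}\bigr\}\le1-c\quad\text{almost surely}.
\]
Then $H_X$ is localized at low energies.
\end{theorem}

For independent occupation variables this is the theorem of \cite{BK}, in the strengthened form of \cite{GK}. Here $X$ may be the set of plus spins in any Ising model with summable couplings, at any positive temperature.

In all three cases arbitrarily large cubes are almost surely free of potential. Hence $\sigma(H_X)=[0,\infty)$, and the interval of localization lies in the spectrum. The theorems do not cover bounded displacements, sign-changing $u$, or Coulomb gases, and the constants $E_0$ and $\zeta$ that we obtain are small.

Our starting point is the idea of \cite{GHK}: enlarge the probability space so that the configuration contains two-valued variables. Related decompositions of real random variables are studied in \cite{AGKW}. For the displaced lattice, the two values correspond to a group of impurities that either sits at one place or forms a wall around that place. Other impurities screen the interior of the wall. The resulting perturbation has mean zero, but its positive part dominates on every solution of the eigenvalue equation.

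As in \cite{BK}, the Wegner estimate is proved inside the induction, using free sites and quantitative unique continuation. We do not use Sperner's lemma. Instead we reveal the free sites in successive shells around the resonant region, until no eigenvalue can reach the given energy. Revealing the potential outward to reduce an eigenvalue count is an idea of Imbrie \cite{I}, developed further by Liu, Shi and Zhang \cite{LSZ}. The main new step is Lemma~\ref{lemswitch}, which shows that the count drops with probability bounded below. That lemma needs neither monotone perturbations nor independent variables. All our probability estimates are uniform in the exterior configuration, which removes the need for mixing.

Section~\ref{secpre} introduces a class of models containing our three examples and collects the analytic tools. Section~\ref{secfin} defines regular and free sites. The estimates at the first scale are in Section~\ref{secinit}, and the induction is in Section~\ref{secMSA}. Section~\ref{secend} deduces the theorems.

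\section{Preliminaries}\label{secpre}

\subsection{Block models}

Consider random variables $(\omega_j,\eps_j)$, $j\in\Z^d$, called \emph{blocks}. The $\omega_j$ take values in a standard Borel space, and $\eps_j\in\{0,1\}$. Each value $\omega$ determines, measurably, two bounded functions $W,w$ of compact support with $W\ge0$ and $W+w\ge0$. Its \emph{size} is the least $r\ge1$ such that $W+|w|\le r\one_{\{|x|\le r\}}$. We write $W_j,w_j,r_j$ for the objects attached to $\omega_j$. For a fixed spacing $b\ge1$ we set
\begin{equation}\label{blockV}
H=-\Delta+V,\qquad V=\sum_{j\in\Z^d}v_j(\cdot-bj),\qquad v_j=W_j+\eps_jw_j\ge0 .
\end{equation}
Fix constants $c\in(0,\frac1{24}]$ and $\kappa,\alpha\in(0,1]$, and let $w_\pm=\max\{\pm w,0\}$.

\begin{definition}
A value $\omega$ is a \emph{switch} if the following hold.
\begin{enumerate}
\item[(S1)] Its size is at most $1/c$, and each of $|w|$ and $W-w_-$ is at least $c$ on some ball of radius $c$.
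\item[(S2)] $-\frac12\Delta+W-w_--2\kappa|w|\ge0$ as a quadratic form.
\item[(S3)] There is a Lipschitz function $0\le\theta\le1$ such that $\theta=1$ on $\{w<0\}$, $\sum_i(\partial_i\theta)^2\le w_+$, and $W-w_-\ge1+100\kappa^{-1}w_-$ on $\{\theta\neq0\}$.
\end{enumerate}
\end{definition}

Let $\cF_j$ be generated by all blocks other than $j$. We call \eqref{blockV} a \emph{block model} if, for some measurable set $\mathcal A$ of switches and all $j$, almost surely:
\begin{enumerate}
\item[(H1)] $\P\{r_j>t\mid\cF_j\}\le c^{-1}\e^{-t^\alpha}$ for all $t\ge1$;
\item[(H2)] $\P\{\omega_j\in\mathcal A\mid\cF_j\}\ge c$;
\item[(H3)] $c\le\P\{\eps_j=1\mid\cF_j,\omega_j\}\le1-c$.
\end{enumerate}
We say that the site $j$ is a switch if $\omega_j\in\mathcal A$. By (H1), $V$ is almost surely locally bounded, so $H$ is essentially self-adjoint on $C_c^\infty(\R^d)$.

\begin{theorem}\label{thmblock}
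Every block model is localized at low energies.
\end{theorem}

If a cube $Q$ of side $s\ge1$ contains a ball $B$ of radius $c$, the Poincar\'e inequality gives
\begin{equation}\label{poinc}
\norm{\phi}^2_{L^2(Q)}\le C_{d,c}\,s^{d+2}\bigl(\norm{\nabla\phi}^2_{L^2(Q)}+\norm{\phi}_{L^2(B)}^2\bigr).
\end{equation}
In particular, if $w\ge0$ and (S1) holds, then (S2) holds for small $\kappa=\kappa(d,c)$, and (S3) holds with $\theta=0$.

\subsection{Marking the point processes}

\begin{proposition}\label{propmark}
After enlarging the probability space, the operators in Theorems~\ref{thmdisp}, \ref{thmgibbs} and \ref{thmalloy} are block models.
\end{proposition}

\begin{proof}
Positions in block $j$ are measured from $bj$.

\emph{The displaced lattice.} Given a compact set $K$ and $\Theta>0$, there is a finite list $z_1,z_2,\dots\in K$ such that $\sum_iu(\cdot-z_i')\ge\Theta$ on $K$ whenever each $z_i'$ is \emph{near} $z_i$, meaning $|z_i'-z_i|<\delta_-/2$. Indeed, take a $\delta_-/2$-net of $K$ and repeat its points. Let $\varrho=\delta_++\delta_-$. Choose such a list $z_1,\dots,z_n$ for
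\[
K_1=\{3\varrho\le|x|\le3\varrho+1\},\qquad\Theta=1 .
\]
Choose a second list $z_{n+1},\dots,z_{n'}$ for
\[
K_2=\{|x|\le4\varrho+1\},\qquad\Theta=1+100nu_+ .
\]
By repeating points we may assume $n'=b^d$ with $b$ an integer.

Block $j$ consists of the $b^d$ impurities with labels in $bj+\{0,\dots,b-1\}^d$, numbered $1,\dots,n'$. Let $A^1$ be the event that impurity $i$ is near $z_i$ for every $i$. Let $A^0$ be the event that impurities $1,\dots,n$ are near $0$ and impurity $i$ is near $z_i$ for $i>n$. These events are disjoint and have positive probability.

On $A^0\cup A^1$ set $\eps_j=\one_{A^1}$. For each $i\le n$, sample an independent ghost position from the law of impurity $i$, conditioned on the alternative that did not occur. Let $\omega_j$ record the positions $z_i'$ near $z_i$ for $i\le n'$ and the positions $z_i''$ near $0$ for $i\le n$, without recording which are ghosts. Put
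\[
W=\sum_{i>n}u(\cdot-z_i')+\sum_{i\le n}u(\cdot-z_i''),\qquad
w=\sum_{i\le n}u(\cdot-z_i')-\sum_{i\le n}u(\cdot-z_i'') .
\]
Given $\omega_j$, the odds of $\eps_j=1$ are $\P(A^1)/\P(A^0)$. Off $A^0\cup A^1$, let $\omega_j$ record the actual positions, let $W$ be their potential, put $w=0$, and let $\eps_j$ be an independent fair coin.

The two sums in $w$ have disjoint supports contained in $K_2$. We have $|w|\le nu_+$, $w_+\ge1$ on $K_1$, and $W-w_-\ge1+100nu_+$ on $K_2$. Hence (S1)--(S3) hold on $A^0\cup A^1$ with $\kappa=1$ and $\theta=\min\{1,(3\varrho+1-|x|)_+\}$. The blocks are independent, so (H2) and (H3) hold. The size of a block is at most a constant times $1+\max|\xi_i|$, the maximum being over its labels. This gives (H1) with a smaller exponent.

\emph{The Gibbs process.} Let $b=10(r_0+1)$, and let block $j$ consist of the points in the cube $Q$ of side $b$ centered at $bj$. Fix unit cubes $Q',Q''\subset Q$ at distance greater than $r_0$ from each other and from $\partial Q$. Let $A^0$ be the event that $X\cap Q=\{x'\}$ with $x'\in Q'$. Let $A^1$ be the event that $X\cap Q=\{x',x''\}$ with $x'\in Q'$ and $x''\in Q''$. On $A^0$, sample a ghost point $x''$ uniformly in $Q''$. On $A^0\cup A^1$ put
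\[
\omega_j=(x',x''),\qquad\eps_j=\one_{A^1},\qquad W=u(\cdot-x'),\qquad w=u(\cdot-x'').
\]
This is a switch, since $w\ge0$. Off $A^0\cup A^1$ proceed as before.

Condition on $Y=X\setminus Q$ and on the auxiliary variables of the other blocks. In \eqref{DLR} we have $1\le Z_Q(Y)\le\e^{z_+b^d}$. Thus $Q$ contains $n$ points with probability at most $(z_+b^d)^n/n!$, which gives (H1). The event $A^0$ has probability at least $z_-\e^{-z_+b^d}$, which gives (H2). Given also $\omega_j=(x',x'')$, the odds of $\eps_j=1$ are $\lambda(x'',Y\cup\{x'\})\in[z_-,z_+]$, which gives (H3).

\emph{The alloy.} Let $b=2$, and let block $j$ consist of the sites $2j+\{0,1\}^d$. Let $\eps_j$ be the occupation number of $2j+e_1$, so that $w=u(\cdot-e_1)$, and let $\omega_j$ record the other occupation numbers. The block is a switch when $2j\in X$. Finite energy gives (H2) and (H3), and the sizes are bounded.
\end{proof}

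The dilation $x\mapsto bx$ multiplies potentials and energies by $b^2\ge1$. It preserves (S2) and (S3), and it preserves the other conditions after a change of constants. So from now on $b=1$, and $v_j,W_j,w_j$ denote the functions translated to the site $j$. Constants $C$ depend only on $d,c,\kappa,\alpha$, and ``large'' refers to these parameters. All operators are real, and we work with real-valued functions.

\subsection{Analytic tools}

If $\psi\in H^2_{\rm loc}$, $f=(-\Delta+V-E)\psi$, and $\theta$ is Lipschitz with compact support, then
\begin{equation}\label{IMS}
\norm{\nabla(\theta\psi)}^2+\int(V-E)(\theta\psi)^2=\norm{\psi\nabla\theta}^2+\int\theta^2\psi f .
\end{equation}
When $V-E\ge-C$, this bounds $\nabla\psi$ locally in terms of $\psi$ and $f$.

We use the quantitative unique continuation principle of \cite{BK} in the following form. It is the homogeneous case of \cite[Theorem~3.2]{BKl}, applied to a unit cube.

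\begin{lemma}\label{lemUC}
There is $C_d$ with the following property. Let $\psi\in H^2_{\rm loc}(\R^d)$ solve $-\Delta\psi+V\psi=0$, where $|V|\le K$ and $K\ge1$. Suppose $\chi_x\psi\ne0$, $2\le|z-x|\le R$, and $0<\delta\le\frac1{24}$. Then
\[
\log\frac{\norm{\chi_x\psi}}{\norm{\psi}_{L^2(B(z,\delta))}}\le C_dK^{2/3}\log\frac R\delta\,\Bigl(R^{4/3}+\log\frac{\norm{\psi}_{L^2(B(x,C_dR))}}{\norm{\chi_x\psi}}\Bigr).
\]
\end{lemma}

For a self-adjoint operator $A$ let $\cN(A,r)=\dim\Ran\one_{[-r,r]}(A)$. By the spectral theorem, $\cN(A,r)\ge k$ if and only if $\norm{Af}\le r\norm f$ on some $k$-dimensional subspace of the domain.

\begin{lemma}\label{lembranch}
Let $A$ be self-adjoint with compact resolvent, and let $Q\ge0$ be bounded. Let $\rho>0$ and $0<\beta_-\le\beta_+<\eta/(2\rho)$. Suppose that $\beta_-\le\scal{f,Qf}\le\beta_+$ for every normalized eigenvector $f$ of $A+\mu Q$, $|\mu|\le\rho$, with eigenvalue in $[-\eta,\eta]$. Then
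\[
\cN(A,\rho\beta_-)\le\sum_{|\mu|\le\rho}\dim\ker(A+\mu Q)\le\cN(A,\rho\beta_+).
\]
\end{lemma}

\begin{proof}
The eigenvalues of $A+\mu Q$ can be labeled as analytic functions of $\mu$ \cite[Theorem~VII.3.9]{K}. For $|\mu|\le\rho$, each has derivative in $[\beta_-,\beta_+]$ while it lies in $[-\eta,\eta]$. A branch with a zero in $[-\rho,\rho]$ therefore stays in $[-\eta,\eta]$ on that interval. It has only one zero there, and its modulus at $\mu=0$ is at most $\rho\beta_+$. Likewise, a branch of modulus at most $\rho\beta_-$ at $\mu=0$ has a zero in $[-\rho,\rho]$.
\end{proof}

\section{Finite volume and free sites}\label{secfin}

\subsection{Regular sites}

The numbers $m,E_0\in(0,1]$ will be chosen in Section~\ref{secinit}. Scales are integers, and $E\in[0,E_0]$. Set
\[
\norm g_{x,r}=\max_{y\in\Lambda_r(x)}\e^{-m|y-x|}\norm{\chi_yg}.
\]

\begin{definition}
A site $x\in\Z^d$ is \emph{$\ell$-regular} for a potential $V$ at energy $E$ if, for all $\psi\in H^2_{\rm loc}(\R^d)$ and $f=(-\Delta+V-E)\psi$,
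\begin{equation}\label{reg}
\norm{\chi_x\psi}\le\e^{\sqrt\ell}\norm f_{x,\ell}+\tfrac12\norm\psi_{x,\ell}.
\end{equation}
\end{definition}

This property depends only on $V$ in $\{|y-x|\le\ell+\frac12\}$. It can be tested on countably many $\psi$, so it is measurable. An $\ell$-regular site is $L$-regular for every $L\ge\ell$. If all sites of $\Lambda_{n\ell}(x)$ are $\ell$-regular, iterating \eqref{reg} gives
\begin{equation}\label{iter}
\norm{\chi_x\psi}\le2\e^{\sqrt\ell}\norm f_{x,n\ell}+2^{-n}\norm\psi_{x,n\ell}.
\end{equation}
If $x$ is $\ell$-regular at $E$, and $\psi$ solves the eigenvalue equation at an energy $E'$, then
\begin{equation}\label{sub}
\norm{\chi_x\psi}\le\tfrac34\norm\psi_{x,\ell}\quad\text{whenever }|E'-E|\le\eta_\ell:=\tfrac14\e^{-\sqrt\ell}.
\end{equation}

\subsection{Free sites}

Let $V^{(\ell)}$ be the sum of those $v_j$ for which $r_j\le\ell^{1/(d+2)}$. For large $\ell$ we have $0\le V^{(\ell)}\le\ell/4$, and all switches are retained. The $\ell$-regularity of $x$ for $V^{(\ell)}$ depends only on the blocks in $\Lambda_{2\ell}(x)$.

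At a switch $j$, an \emph{admissible} potential is a function
\begin{equation}\label{adm}
W_j+\tfrac12w_j+t|w_j|,\qquad|t|\le\tfrac12+2\kappa,
\end{equation}
where $t$ is constant on each of the sets $\{w_j>0\}$ and $\{w_j<0\}$. Both possible values of $v_j$ are admissible. Every admissible potential is at least $W_j-w_{j,-}-2\kappa|w_j|$, and it lies between $-2/c$ and $3/c$.

\begin{definition}
A site $j$ is \emph{$\ell$-free} at energy $E$ if it is a switch and all sites of $\Lambda_{2\ell}(j)$ are $\ell$-regular for every potential obtained from $V^{(\ell)}$ by replacing $v_j$ with an admissible potential.
\end{definition}

This event depends only on the blocks in $\Lambda_{4\ell}(j)$, and it does not depend on $\eps_j$.

Let $\mathcal G_\ell$ be generated by the blocks outside $\Lambda_{5\ell}(0)$. Define $p(\ell)$ and $q(\ell)$ as the least numbers such that, almost surely,
\begin{equation}\label{pq}
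\begin{aligned}
\P\{0\text{ is not $\ell$-regular for }V^{(\ell)}\mid\mathcal G_\ell\}&\le p(\ell),\\
\P\{0\text{ is a switch but is not $\ell$-free}\mid\mathcal G_\ell\}&\le q(\ell),
\end{aligned}
\end{equation}
for every $E\in[0,E_0]$ and every block model with constants $c,\kappa,\alpha$.

Conditions (H1)--(H3) are invariant under all permutations of the blocks. Hence \eqref{pq} holds at every site, and it also holds when finitely many distinct blocks are arranged on a torus of side greater than $10\ell+1$.

\section{Estimates at the initial scale}\label{secinit}

\begin{proposition}\label{propinit}
Let $\ell$ be large, $E_0=(\log\ell)^{-2d-5}$, and $m=\frac14\sqrt{E_0}$. Then
\[
\max\{p(\ell),q(\ell)\}\le(7\ell)^d(1-c)^{\frac12\log^2\ell}.
\]
\end{proposition}

\begin{proof}
Tile $\R^d$ by cubes of side $s=\lceil\log^2\ell\rceil$. Consider the event that each tile meeting $\{|y|\le3\ell\}$ contains a switch $i\ne0$ at distance greater than $1/c$ from its boundary. Each tile has at least $s/2$ eligible sites. By (H2), the event fails with conditional probability at most $(7\ell)^d(1-c)^{s/2}$.

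Suppose it occurs. Let $V'$ be $V^{(\ell)}$ or, if $0$ is a switch, $V^{(\ell)}$ with $v_0$ replaced by an admissible potential. By (S2), then by (S1) and \eqref{poinc} on each tile,
\[
\norm{\nabla\phi}^2+\int V'\phi^2\ge C^{-1}s^{-d-2}\norm\phi^2\ge4E_0\norm\phi^2
\]
for all $\phi\in H^1$ supported in $\{|y|\le3\ell\}$.

Let $x\in\Lambda_{2\ell}(0)$, and apply \eqref{IMS} with
\[
\theta(y)=\e^{-2m|y-x|}\min\{1,(\ell-|y-x|)_+\}.
\]
The squared length of $\nabla\theta$ is at most $8m^2\theta^2+2\e^{-4m(\ell-1)}\one_{\{|y-x|\le\ell\}}$, and $8m^2=E_0/2$. Thus
\[
2E_0\norm{\theta\psi}^2\le2\e^{-4m(\ell-1)}\norm{\one_{\{|y-x|\le\ell\}}\psi}^2+\norm{\theta\psi}\,\norm{\theta f}.
\]
It follows that
\[
\norm{\chi_x\psi}\le CE_0^{-1}\ell^{d/2}\bigl(\norm f_{x,\ell}+\e^{-m\ell}\norm\psi_{x,\ell}\bigr),
\]
which implies \eqref{reg} for large $\ell$. So all sites of $\Lambda_{2\ell}(0)$ are regular for $V'$.
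\end{proof}

\section{The multiscale analysis and the Wegner estimate}\label{secMSA}

Set $\gamma=\alpha/(120d(d+2))$.

\begin{proposition}\label{propMSA}
Let $m,E_0\in(0,1]$. Let $\ell$ be large, independently of $m$ and $E_0$, and let $L=\ell^{60d}$. If $p(\ell)\le L^{-d-1}$ and $q(\ell)\le c/2$, then
\[
p(L)\le\e^{-L^\gamma}\qquad\text{and}\qquad q(L)\le q(\ell)+\ell^{-1}.
\]
\end{proposition}

We prove this through a sequence of lemmas. The first is independent of the Schr\"odinger operator.

\subsection{Changing one variable}

For $\tau\in\{0,1\}^n$, let $\tau^{(j)}$ be $\tau$ with its $j$th entry changed.

\begin{lemma}\label{lemswitch}
Let $D$ be self-adjoint, with $\cN(D,\frac12+\kappa)=k$ and $1\le k<\infty$. Let $\pi_1,\dots,\pi_n$ be orthogonal projections with sum $1$, and let $\pi_j^-\le\pi_j$ be orthogonal projections. Set
\[
\sigma_j=\pi_j-2\pi_j^-,\qquad\Sigma_\tau=\sum_j(\tau_j-\tfrac12)\sigma_j,\qquad D_\tau=D+\Sigma_\tau .
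\]
Assume that, for all $j$, all $\tau$, and all $f$ in the domain of $D$,
\begin{equation}\label{screen}
\norm{\pi_j^-f}\le\tfrac{\sqrt\kappa}{10}\bigl(\norm{\pi_jf}+\norm{D_\tau f}\bigr).
\end{equation}
Let $\nu$ be a probability measure on $\{0,1\}^n$ with $\nu(\tau^{(j)})\ge c\,\nu(\tau)$ for all $\tau$ and $j$. Then, for $\delta=\kappa^3/(6400n)$,
\[
\nu\{\tau;\ \cN(D_\tau,\delta)\ge k\}\le1-c\kappa^2/17 .
\]
\end{lemma}

\begin{proof}
Call this set $\cS$, and assume it is not empty. For $\tau\in\cS$ choose a $k$-dimensional space $\cV_\tau$ on which $\norm{D_\tau f}\le\delta\norm f$. Let $\vartheta=\kappa/(8\sqrt n)$, so that $\delta=\kappa\vartheta^2/100$. Define
\[
Z(\tau)=\{j;\ \norm{\pi_jf}\ge\vartheta\text{ for some unit vector }f\in\cV_\tau\}.
\]
Note that $\Sigma_\tau^2=\frac14$. By assumption, there is no $(k+1)$-dimensional space on which
\begin{equation}\label{forbid}
\norm{Dh}\le(\tfrac12+\kappa)\norm h .
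\end{equation}

\emph{Step 1: if $\tau\in\cS$ and $j\in Z(\tau)$, then $\tau'=\tau^{(j)}\notin\cS$.} Suppose $\tau'\in\cS$. Fix a unit vector $f_0\in\cV_\tau$ with $\norm{\pi_jf_0}\ge\vartheta$. For $f\in\R f_0$ and $f'\in\cV_{\tau'}$ put
\[
h=f+f',\qquad N=\norm f+\norm{f'},\qquad P=\norm{\pi_jf}^2+\norm{\pi_jf'}^2,\qquad Y=|\scal{f,\pi_jf'}|.
\]
Since $D_{\tau'}-D_\tau=\pm\sigma_j$, we have $|\scal{f,\sigma_jf'}|\le2\delta\norm f\norm{f'}\le\delta N^2/2$. Writing $\p_j=\sigma_j+2\pi_j^-$ and using \eqref{screen}, we get
\begin{equation}\label{Y}
Y\le\tfrac\kappa{50}P+\delta N^2 .
\end{equation}
Now $\norm h^2\ge\norm{\pi_jh}^2\ge P-2Y$, so $P\le2\norm h^2+4\delta N^2$. Also $N\le2\norm f+\norm h$, so
\[
N^2\le8\vartheta^{-2}P+2\norm h^2\le18\vartheta^{-2}\norm h^2+\tfrac12N^2 .
\]
Thus $N\le6\norm h/\vartheta$. In particular, the vectors $h$ form a space of dimension $k+1$. Substituting these bounds in \eqref{Y} gives $Y\le\frac45\kappa\norm h^2$.

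Since $\Sigma_{\tau'}=\Sigma_\tau(1-2\pi_j)$,
\[
\norm{\Sigma_\tau f+\Sigma_{\tau'}f'}^2=\tfrac14\norm{h-2\pi_jf'}^2=\tfrac14\norm h^2-\scal{f,\pi_jf'}.
\]
Therefore
\[
\norm{Dh}\le\delta N+\bigl(\tfrac14\norm h^2+Y\bigr)^{1/2}\le\bigl(\tfrac6{100}\kappa+\tfrac12+\tfrac45\kappa\bigr)\norm h .
\]
This is \eqref{forbid}, a contradiction.

\emph{Step 2: the sets $Z(\tau)$ overlap.} Fix $\tau^0\in\cS$ and a unit vector $g\in\cV_{\tau^0}$. We claim that
\begin{equation}\label{overlap}
\sum_{j\in Z(\tau)}\norm{\pi_jg}^2>\kappa^2/16\quad\text{for all }\tau\in\cS .
\end{equation}
Suppose this fails for some $\tau$. Write $\pi_Z=\sum_{j\in Z(\tau)}\pi_j$, so that $\norm{\pi_Zg}\le\kappa/4$. For $f\in\cV_\tau$ we have $\norm{(1-\pi_Z)f}\le\frac\kappa8\norm f$. Let $\tilde\tau$ agree with $\tau$ on $Z(\tau)$ and with $\tau^0$ elsewhere. Then
\[
\norm{D_{\tilde\tau}f}\le\tfrac\kappa4\norm f,\qquad\norm{D_{\tilde\tau}g}\le\tfrac{3\kappa}8,\qquad|\scal{f,g}|\le\tfrac38\norm f .
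\]
For $h=f+tg$ we obtain
\[
\norm h^2\ge\tfrac58(\norm f^2+t^2),\qquad\norm{D_{\tilde\tau}h}^2\le\tfrac{13}{64}\kappa^2(\norm f^2+t^2)\le\kappa^2\norm h^2 .
\]
So \eqref{forbid} holds on a space of dimension $k+1$. This contradiction proves \eqref{overlap}.

\emph{Step 3.} By the first two steps and the assumption on $\nu$,
\[
\frac{\kappa^2}{16}\,\nu(\cS)\le\sum_j\norm{\pi_jg}^2\,\nu\{\tau;\ \tau^{(j)}\notin\cS\}\le c^{-1}\bigl(1-\nu(\cS)\bigr).
\]
The lemma follows.
\end{proof}

\subsection{Prepared configurations}

Assume the hypotheses of Proposition~\ref{propMSA}, and fix $E$. Probabilities are now conditional on $\mathcal G_L$. Place the blocks of $\Lambda_{2L}(0)$ on the torus $\T=\R^d/(4L+1)\Z^d$, keeping the $v_j$ with $r_j\le\ell^{1/(d+2)}$. Let $H_\T$ be the resulting operator on $L^2(\T)$. Regularity and freeness refer to scale $\ell$ and to the periodic extension of its potential.

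Fix a maximal set of sites of $\T$ at mutual distance at least $11\ell$, called \emph{candidates}. Let $S$ be the set of free candidates. A configuration is \emph{prepared} if:
\begin{enumerate}
\item[(P1)] every block in $\Lambda_{2L}(0)$ has size at most $\ell^{1/(d+2)}$;
\item[(P2)] for every site $x$ of $\T$ there is $j\in S$ with $\ell\le|j-x|\le\ell^2$;
\item[(P3)] all non-regular sites lie in a nonempty union $\cC$ of at most $\ell$ boxes $\Lambda_{10\ell}(y_i)$.
\end{enumerate}

\begin{lemma}\label{lemprep}
The configuration is prepared with probability at least $1-\frac12\e^{-L^\gamma}$.
\end{lemma}

\begin{proof}
By (H1), condition (P1) fails with probability at most $CL^d\exp(-\ell^{\alpha/(d+2)})$.

Given the blocks at distance greater than $5\ell$ from it, a candidate is free with probability at least $c-q(\ell)\ge c/2$. For each $x$ there are at least $\ell/50$ candidates in the range specified in (P2). By successive conditioning, (P2) fails with probability at most $CL^d(1-c/2)^{\ell/50}$.

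If (P3) fails, there are $\ell$ non-regular sites at mutual distance greater than $10\ell$. By successive conditioning, this has probability at most $((4L+1)^dp(\ell))^\ell\le\e^{-\ell}$.

Since $L^\gamma=\ell^{\alpha/(2d+4)}$, the lemma follows.
\end{proof}

The set $S$ does not depend on the variables $\eps_j$ of the candidates. Moreover, the set of non-regular sites does not change if we put arbitrary admissible potentials at the sites of $S$. Indeed, a site within $2\ell$ of some $j\in S$ is regular for every such choice, and the other sites do not see these potentials.

We may therefore fix all the $\omega_j$, and all $\eps_j$ with $j\notin S$, so that (P1)--(P3) hold, and then fix $\cC$. By (H3), for almost every such choice the conditional law $\nu$ of $(\eps_j)_{j\in S}$ satisfies $\nu(\tau^{(j)})\ge c\,\nu(\tau)$. This property persists under conditioning on some of the entries.

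An \emph{admissible operator} is obtained from $H_\T$ by putting admissible potentials at the sites of $S$. Its potential lies in $[-2/c,\ell/2]$. Let $\sd(x)=\dist(x,\cC)$ and $T=\ell^{6d}$. For $1\le i\le T$ put
\[
S_i=\{j\in S;\ \sd(j)\ge i\ell^6\},\qquad U_i=\sum_{j\in S_i}|w_j| .
\]
The terms in this sum have disjoint supports.

\begin{lemma}\label{lemeig}
Let $H'$ be an admissible operator. Then $\cN(H'-E,\eta_\ell)\le\ell^{4d}$. If $\psi$ is a normalized eigenfunction of $H'$ with eigenvalue within $\eta_\ell$ of $E$, then $a_i=\norm{U_i^{1/2}\psi}$ satisfies
\begin{equation}\label{ai}
a_1\le\e^{-\ell},\qquad a_{i+1}\le\e^{-\ell}a_i\quad(1\le i<T),\qquad a_T\ge\e^{-\ell^{21d}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $M(r)=\max_{\sd(x)\ge r}\norm{\chi_x\psi}$. By \eqref{sub} and (S1),
\begin{equation}\label{M}
M(r+\ell)\le\tfrac34M(r)\quad(r\ge0),\qquad a_i\le L^dM(i\ell^6-\ell).
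\end{equation}
This gives the bound on $a_1$. It also shows that at least half the mass of $\psi$ lies in the cells with $\sd(x)\le\ell^2$. There are at most $\ell(3\ell^2)^d$ such cells. By the Feynman--Kac formula,
\[
\tr\chi_x\one_{(-\infty,2]}(H')\chi_x\le\e^2\tr\chi_x\e^{-H'}\chi_x\le C .
\]
Summing over an orthonormal set of eigenfunctions gives the bound on $\cN$.

For $j\in S$, let $B_j$ be a ball of radius $c$ on which $|w_j|\ge c$. We apply Lemma~\ref{lemUC} to the periodic extension of $\psi$, with $K=\ell$ and $R\le\ell^{14d}$. Then $C_dK^{2/3}\log(R/c)\le\ell$, and the ball $B(x,C_dR)$ embeds in $\T$.

Choose $x_0$ with $\norm{\chi_{x_0}\psi}\ge L^{-d}$, and let $r_*=T\ell^6\le\ell^{12d}$. On a coordinate line through $x_0$, at most $5\ell r_*$ sites have $\sd(x)<2r_*$. So there is $x$ with $\sd(x)\ge2r_*$ and $2\ell^2\le|x-x_0|\le6\ell r_*$. By (P2), some $j\in S_T$ lies within $\ell^2$ of $x$. Lemma~\ref{lemUC}, applied to $x_0$ and $B_j$ with $R=\ell^{14d}$, gives
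\[
a_T\ge\sqrt c\,\norm\psi_{L^2(B_j)}\ge\sqrt c\,L^{-d}\exp\bigl(-\ell(\ell^{19d}+d\log L)\bigr)\ge\e^{-\ell^{21d}} .
\]

Now fix $i<T$. For $0\le n\le\ell^2$ let $M_n=M(i\ell^6+n\ell^3)$. These numbers are positive by \eqref{M} and the bound on $a_T$. For $n\ge1$ choose a site $x$ attaining $M_n$, and choose $j$ as in (P2). Then $j\in S_i$. With $R=2\ell^2$ we have $\norm\psi_{L^2(B(x,C_dR))}\le L^dM_{n-1}$. Lemma~\ref{lemUC} gives
\[
\log(M_n/a_i)\le\ell^4+\ell\log(M_{n-1}/M_n).
\]
In terms of $y_n=\log(M_n/a_i)$, this says
\[
y_n-\ell^4\le\tfrac\ell{\ell+1}\,(y_{n-1}-\ell^4).
\]
Since $y_0\le\ell^{21d}$, we get $y_{\ell^2}\le\ell^4+1$. That is, $M(i\ell^6+\ell^5)\le\e^{\ell^4+1}a_i$. By \eqref{M},
\[
a_{i+1}\le L^d\,(\tfrac34)^{\ell^5-\ell^4-1}\e^{\ell^4+1}a_i\le\e^{-\ell}a_i .\qedhere
\]
\end{proof}

\subsection{The Wegner estimate}

\begin{lemma}\label{lemwegner}
With $\nu$-probability at least $1-\e^{-\ell}$ we have $\dist(E,\sigma(H_\T))\ge\e^{-\ell^{22d}}$.
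\end{lemma}

\begin{proof}
Let $H_i$ be $H_\T$ with $\eps_j$ replaced by $\frac12$ for all $j\in S_i$. With $\rho=\frac12+\kappa$, define
\[
k_i=\sum_{|\mu|\le\rho}\dim\ker(H_i+\mu U_i-E).
\]
This number depends only on the $\eps_j$ with $j\notin S_i$. The operators $H_i+\mu U_i$ are admissible, so Lemmas~\ref{lembranch} and \ref{lemeig} give $k_i\le\ell^{4d}$.

\emph{Step 1: reduction to the free sites.} Since $k_i$ is finite, we can choose $\mu_0$ with $E\notin\sigma(H_i+\mu_0U_i)$. The operator
\[
\Gamma=U_i^{1/2}(H_i+\mu_0U_i-E)^{-1}U_i^{1/2}\quad\text{on }L^2(\{U_i>0\})
\]
is compact and self-adjoint. It is also injective. Indeed, if $\Gamma g=0$, then $\psi=(H_i+\mu_0U_i-E)^{-1}U_i^{1/2}g$ is an $H^2$ function vanishing on $\{U_i>0\}$. So $\Delta\psi=0$ almost everywhere on that set, and $g=0$.

Thus $D_i=\Gamma^{-1}-\mu_0$ is self-adjoint with compact resolvent. The relation $D_if=g$ holds if and only if there is $\psi\in H^2(\T)$ with
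\begin{equation}\label{Di}
f=U_i^{1/2}\psi,\qquad(H_i-E)\psi=U_i^{1/2}g .
\end{equation}
The function $\psi$ is unique and depends linearly on $f$. For a bounded function $t$, the map $\psi\mapsto f$ identifies $\ker(H_i+tU_i-E)$ with $\ker(D_i+t)$. In particular,
\[
k_i=\cN(D_i,\rho).
\]

For $j\in S_i$, let $\pi_j$ and $\pi_j^-$ be multiplication by the indicators of $\{w_j\ne0\}$ and $\{w_j<0\}$. Define $\sigma_j$, $\Sigma_\tau$ and $D_{i,\tau}=D_i+\Sigma_\tau$ as in Lemma~\ref{lemswitch}. Then $D_{i,\tau}f=g$ corresponds to \eqref{Di} with $H_i$ replaced by the operator in which $\eps_j=\tau_j$ on $S_i$.

Apply \eqref{IMS} to that equation, with the function $\theta$ given by (S3) at the site $j$. The other blocks contribute a nonnegative potential, and $E\le1$. Hence
\[
100\kappa^{-1}\norm{\pi_j^-f}^2\le\norm{\pi_jf}^2+\norm{\pi_jf}\,\norm g ,
\]
and \eqref{screen} holds.

\emph{Step 2: $k_{i+1}\le k_i$.} Put $\Sigma'=\sum_{j\in S_i\setminus S_{i+1}}(\eps_j-\frac12)\sigma_j$. Let $f\in\Ran\one_{[-\rho,\rho]}(D_{i+1})$, let $\psi$ be the associated function, and set $\tilde f=U_i^{1/2}\psi$. Then $D_i\tilde f=D_{i+1}f-\Sigma'\tilde f$, and the two terms have disjoint supports. Therefore
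\[
\norm{D_i\tilde f}^2\le\rho^2\norm f^2+\tfrac14\norm{\tilde f-f}^2\le\rho^2\norm{\tilde f}^2 .
\]
The map $f\mapsto\tilde f$ is linear and injective, which proves the claim.

\emph{Step 3: the count often drops.} Suppose $k_{i+1}=k_i=k\ge1$. Set $A=D_i+\Sigma'$ and $Q=\sum_{j\in S_{i+1}}\pi_j$. By Step 1,
\[
\sum_{|\mu|\le\rho}\dim\ker(A+\mu Q)=k_{i+1}=k .
\]
Let $f$ be a normalized eigenvector of $A+\mu Q$, $|\mu|\le\rho$, with eigenvalue in $[-\kappa,\kappa]$. By \eqref{adm} and \eqref{Di}, $f=U_i^{1/2}\psi$, where $\psi$ is an eigenfunction of an admissible operator with eigenvalue $E$. Lemma~\ref{lemeig} then gives
\[
\e^{-\ell^{21d}}\le\norm{Qf}\le\e^{-\ell}.
\]
By Lemma~\ref{lembranch}, $A$ has $k$ orthonormal eigenvectors with eigenvalues of modulus at most $\rho\e^{-2\ell}$. On their span, $\norm{Qf}\le\sqrt k\,\e^{-\ell}\norm f$. For $\tau=(\eps_j)_{j\in S_i}$ and $f$ in this span,
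\[
\norm{D_{i,\tau}f}\le\norm{Af}+\tfrac12\norm{Qf}\le\e^{-\ell/2}\norm f .
\]
Thus $\cN(D_{i,\tau},\e^{-\ell/2})\ge k$. Since $\#S\le(4L+1)^d$, we have $\e^{-\ell/2}\le\kappa^3/(6400\,\#S_i)$, and Lemma~\ref{lemswitch} applies. We conclude that, on $\{k_i\ge1\}$,
\[
\nu\bigl\{k_{i+1}<k_i\bigm|(\eps_j)_{j\notin S_i}\bigr\}\ge c\kappa^2/17 .
\]
The expectation of $2^{k_i}\one_{\{k_i\ge1\}}$ therefore decreases by a factor $1-c\kappa^2/34$ at each step. Hence
\[
\nu\{k_T\ge1\}\le2^{\ell^{4d}}(1-c\kappa^2/34)^{T-1}\le\e^{-\ell}.
\]

\emph{Step 4.} Suppose $k_T=0$. Then $\norm{D_Tf}>\rho\norm f$ for $f\ne0$. So $D_{T,\tau}+\mu$ is injective for all $\tau$ and all $|\mu|\le\kappa$. By Step 1, $E$ is not an eigenvalue of $H_\T+\mu U_T$ for $|\mu|\le\kappa$. These operators are admissible. The lower bound in Lemma~\ref{lembranch}, together with \eqref{ai}, shows that $H_\T$ has no eigenvalue within $\kappa\e^{-2\ell^{21d}}$ of $E$.
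\end{proof}

\subsection{Passing to the next scale}

\begin{lemma}\label{lemnext}
Let $K=\ell^{22d}$. If the configuration is prepared and $\norm{(H_\T-E)^{-1}}\le\e^K$, then the origin is $L$-regular for $V^{(L)}$.
\end{lemma}

\begin{proof}
By (P1), $V^{(L)}$ agrees with the potential of $H_\T$ on $\{|y|\le L+1\}$. Let $\psi$ and $f$ be as in \eqref{reg}, and let $s=K\ell^4$. We first show that, for $|x|\le L-s$,
\begin{equation}\label{across}
\norm{\chi_x\psi}\le\e^{2K}F+\tfrac12\Psi,\qquad F=\max_{y\in\Lambda_s(x)}\norm{\chi_yf},\quad\Psi=\max_{y\in\Lambda_s(x)}\norm{\chi_y\psi}.
\end{equation}
Since $\ell(21\ell+4K\ell^2)<s/4$, there is an integer $r\in[s/4,s/2]$ such that no $y\in\cC$ satisfies $\bigl||y-x|-r\bigr|\le2K\ell^2$. By \eqref{iter} with $n=K\ell$,
\[
\norm{\chi_y\psi}\le2\e^{\sqrt\ell}F+2^{-K\ell}\Psi\quad\text{if }\bigl||y-x|-r\bigr|\le3 .
\]
Let $\theta$ be a smooth cutoff with derivatives up to order two bounded by $C$, equal to $1$ for $|y-x|\le r$ and to $0$ for $|y-x|\ge r+1$. Using \eqref{IMS} to estimate the gradient in $[\Delta,\theta]\psi$, we get
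\[
\norm{\chi_x\psi}\le\e^K\norm{(H_\T-E)\theta\psi}\le\e^KL^d\bigl(3\e^{\sqrt\ell}F+2^{-K\ell}\Psi\bigr).
\]
This proves \eqref{across}.

Represent the centers $y_i$ in $\Lambda_{2L}(0)$. Let $h(r)$ be the Lebesgue measure of
\[
[0,r]\setminus\bigcup_i\bigl[\,|y_i|-2s,\ |y_i|+2s\,\bigr],
\]
and put $\varphi(y)=\e^{-mh(|y|)}$. Then $\varphi(0)=1$, $\varphi(y)\le\e^{4s\ell}\e^{-m|y|}$, and $\varphi(x)\e^{-m|x-y|}\le\varphi(y)$. If $x\in\cC$, then $\varphi$ is constant on $\Lambda_s(x)$. Use \eqref{across} for $x\in\cC$ and \eqref{reg} for $x\notin\cC$. In both cases, for $|x|\le L-s$,
\[
\varphi(x)\norm{\chi_x\psi}\le\e^{2K}\max_{y\in\Lambda_s(x)}\varphi(y)\norm{\chi_yf}+\tfrac12\max_{y\in\Lambda_s(x)}\varphi(y)\norm{\chi_y\psi}.
\]
Iterating $L/s$ times from the origin gives
\[
\norm{\chi_0\psi}\le\e^{4s\ell}\bigl(2\e^{2K}\norm f_{0,L}+2^{-L/s}\norm\psi_{0,L}\bigr).
\]
Since $s\ell\le\ell^{27d}$, $\sqrt L=\ell^{30d}$ and $L/s\ge\ell^{34d}$, this is \eqref{reg} at scale $L$.
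\end{proof}

\begin{proof}[Proof of Proposition~\ref{propMSA}]
Lemmas~\ref{lemprep}, \ref{lemwegner} and \ref{lemnext} give
\[
p(L)\le\tfrac12\e^{-L^\gamma}+\e^{-\ell}\le\e^{-L^\gamma}.
\]

To estimate $q(L)$, suppose that $0$ is $\ell$-free, that all sites of $\Lambda_{2L}(0)$ are $\ell$-regular for $V^{(\ell)}$, and that all blocks in $\Lambda_{4L}(0)$ have size at most $\ell^{1/(d+2)}$. Then all sites of $\Lambda_{2L}(0)$ remain $\ell$-regular when $v_0$ is replaced by an admissible potential. Also $V^{(L)}=V^{(\ell)}$ on $\{|y|\le3L+1\}$. So $0$ is $L$-free. Therefore
\[
q(L)\le q(\ell)+CL^d\bigl(p(\ell)+\exp(-\ell^{\alpha/(d+2)})\bigr)\le q(\ell)+\ell^{-1}.\qedhere
\]
\end{proof}

\section{The proofs of Theorems~\ref{thmdisp}, \ref{thmgibbs} and \ref{thmalloy}}\label{secend}

By Proposition~\ref{propmark}, it suffices to prove Theorem~\ref{thmblock}. Take $L_0$ large, choose $E_0$ and $m$ as in Proposition~\ref{propinit} with $\ell=L_0$, and let $L_{k+1}=L_k^{60d}$. Propositions~\ref{propinit} and \ref{propMSA} give, by induction, $q(L_k)\le c/2$ and
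\begin{equation}\label{pk}
p(L_k)\le\e^{-L_k^\gamma}\quad\text{for all }k\ge1 .
\end{equation}
We pass from fixed energies to $I=[0,E_0]$ by a version of the two-box argument of von Dreifus and Klein \cite{DK1}. Conditioning takes the place of independence.

Fix an integer $n_0$ with $(60d)^{n_0}\gamma\ge2$. For large $k$ put
\[
\ell=L_k,\qquad\ell'=L_{k+n_0},\qquad R=(\ell')^2,\qquad R'=L_{k+n_0+2}.
\]
These are all fixed powers of $\ell$. As $k$ varies, the intervals $[8R,R']$ cover a half-line.

\begin{proposition}\label{proptwobox}
For $x\in\Z^d$ and large $k$ there is an event of probability at least $1-\e^{-\ell^\gamma/2}$ on which the following holds. There is a Borel set $I'\subset I$ such that
\begin{equation}\label{atx}
\norm{\chi_x\one_{I\setminus I'}(H)}\le\e^{-\ell/3}.
\end{equation}
Moreover, whenever $8R\le|y-x|\le R'$,
\begin{equation}\label{aty}
\norm{\chi_y\one_{I'}(H)}\le\e^{-\ell/3},\qquad\norm{\chi_y\psi}\le\e^{-m|y-x|/2},
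\end{equation}
for every normalized eigenfunction $\psi$ of $H$ with eigenvalue in $I'$.
\end{proposition}

\begin{proof}
Divide $I$ into at most $2\e^{3\ell}$ intervals $J$ of length at most $\e^{-3\ell}$, and choose points $E_J\in J$. Let $H^D$ be $-\Delta+V^{(\ell)}$ on $\{|y-x|<2R\}$ with Dirichlet boundary conditions. For each eigenvalue $\lambda\le2$ of $H^D$, take the point $E_J$ of the interval containing $\min\{\lambda,E_0\}$. Let $\cE$ be the set of these points. It has at most $CR^d$ elements, and it depends only on the blocks in $\Lambda_{3R}(x)$. Put
\[
I'=\{E\in I;\ \dist(E,\cE)\le\e^{-\ell}\}.
\]

We require three events.
\begin{enumerate}
\item[(a)] $r_j\le\ell^{1/(d+2)}$ for $|j-x|\le6R'$, and $r_j\le|j-x|/2$ for all other $j$.
\item[(b)] All sites of $\Lambda_R(x)$ are $\ell'$-regular for $V^{(\ell')}$ at every $E_J$.
\item[(c)] All sites $y$ with $4R\le|y-x|\le2R'$ are $\ell$-regular for $V^{(\ell)}$ at every $E\in\cE$.
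\end{enumerate}
By (H1), event (a) fails with probability at most $C(R')^d\exp(-\ell^{\alpha/(d+2)})$. By \eqref{pk}, event (b) fails with probability at most $CR^d\e^{3\ell-\ell^2}$. For (c), condition on the blocks in $\Lambda_{3R}(x)$, which fixes $\cE$. By \eqref{pq} and \eqref{pk}, it fails with probability at most $C(RR')^d\e^{-\ell^\gamma}$. The sum of these bounds is at most $\e^{-\ell^\gamma/2}$. Assume that all three events occur. Then $V=V^{(\ell)}=V^{(\ell')}$ on $\{|y-x|\le3R'\}$.

Suppose $J$ meets $I\setminus I'$. Then $G=(H^D-E_J)^{-1}$ has norm at most $2\e^\ell$. Let $\theta$ be a smooth cutoff with derivatives up to order two bounded by $C$, equal to $1$ for $|y-x|\le R+1$ and to $0$ for $|y-x|\ge R+2$. If $g$ vanishes on $\{|y-x|<R+1\}$, then $Gg$ solves the homogeneous equation there. By (b) and \eqref{iter},
\[
\norm{\chi_xGg}\le2^{1-\ell'}\e^\ell\norm g .
\]
For a unit vector $\psi\in\Ran\one_J(H)$ we have $\norm{\nabla\psi}\le1$ and
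\[
\theta\psi=G\bigl(\theta(H-E_J)\psi-[\Delta,\theta]\psi\bigr).
\]
Thus $\norm{\chi_x\psi}\le2\e^{-2\ell}+C2^{-\ell'}\e^\ell\le3\e^{-2\ell}$. Summing over these intervals $J$,
\[
\norm{\chi_x\one_{I\setminus I'}(H)}^2\le\sum_J\norm{\chi_x\one_J(H)}^2\le18\e^{-\ell},
\]
which gives \eqref{atx}.

Now let $8R\le|y-x|\le R'$. All sites within $|y-x|/2$ of $y$ lie in the annulus of (c). For $E\in\cE$, \eqref{iter} with $n=\ell$ gives
\[
\norm{\chi_y\one_{[E-\e^{-\ell},E+\e^{-\ell}]}(H)}\le2\e^{\sqrt\ell-\ell}+2^{-\ell}.
\]
Summing over $\cE$ gives the first bound in \eqref{aty}.

For an eigenfunction $\psi$ with eigenvalue in $I'$, inequality \eqref{sub} holds throughout the annulus. So the function $y'\mapsto\e^{-m|y'-y|}\norm{\chi_{y'}\psi}$ cannot attain its maximum in the annulus. Outside the annulus it is at most $\e^{-m|y-x|/2}$. This gives the second bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmblock}]
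Given $x$ and $y$ far apart, choose $k$ with $8R\le|y-x|\le R'$. Write $\one_I=\one_{I'}+\one_{I\setminus I'}$ and use Proposition~\ref{proptwobox}. We obtain
\[
\E\sup_{|g|\le1}\norm{\chi_yg(H)\one_I(H)\chi_x}\le2\e^{-\ell/3}+\e^{-\ell^\gamma/2}.
\]
Since $\ell$ is at least a fixed positive power of $|x-y|$, this proves \eqref{corr}.

In particular, almost surely $\sum_y\sup_t\norm{\chi_y\e^{-itH}\one_I(H)\chi_x}<\infty$ for every $x$. By the RAGE theorem, the spectrum in $I$ is pure point.

By the Borel--Cantelli lemma, almost surely the conclusions of Proposition~\ref{proptwobox} hold for each $x$ and all large $k$. Let $E\in I$ be an eigenvalue, and choose $x$ with $\chi_x\one_{\{E\}}(H)\ne0$. By \eqref{atx}, $E\in I'$ for all large $k$. By \eqref{aty}, every normalized eigenfunction with eigenvalue $E$ satisfies
\[
\norm{\chi_y\psi}\le\e^{-m|y-x|/2}
\]
for $y$ outside a bounded set that does not depend on the eigenfunction. This is the required exponential decay. These eigenfunctions are also bounded in $H^1(\R^d)$. The unit ball of the eigenspace is therefore compact, and $E$ has finite multiplicity.
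\end{proof}

\end{document}
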